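\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\tY}{\widetilde Y}
\newcommand{\mm}{\mathbf m}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\subjclass[2020]{32Q56, 32Q28, 32U05, 32W20}
\keywords{Oka manifolds, Stein manifolds, fundamental groups, Monge--Amp\`ere equation}

\begin{document}
\title{The fundamental group of a Stein Oka manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

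\begin{abstract}
Let $Y$ be a Stein manifold and let $\tY\to Y$ be a Galois covering on which all bounded plurisubharmonic functions are constant. We prove that the covering group has no non-abelian free subgroup, and that all solvable or linear quotients of its finitely generated subgroups are virtually nilpotent. This applies to the fundamental group of every Stein Oka manifold. It gives a negative answer to L\'arusson's question on acyclic embeddings and, for Stein manifolds, to Gromov's question on the homotopy types of elliptic manifolds.
\end{abstract}

\maketitle

\section{Introduction}

\emph{Oka manifolds} are the targets for which holomorphic maps from Stein manifolds satisfy the Oka principle with approximation and interpolation, see \cite{For17,FL11}. Those which are themselves Stein coincide with the \emph{elliptic Stein manifolds} of Gromov \cite{Gro89}. They include the Stein homogeneous spaces of complex Lie groups and the Stein manifolds with the density property.

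Two related questions concern their topology. Gromov asked whether every finite complex has the homotopy type of an elliptic manifold \cite[0.7]{Gro89}. L\'arusson asked whether every Stein manifold has an \emph{acyclic embedding} into an elliptic Stein manifold, that is, a proper holomorphic embedding which is a homotopy equivalence (see \cite{Rit13a,Rit13b}). A positive answer to the second question would give a positive answer to the first, with Stein examples.

A connected complex manifold is called \emph{parabolic} if every plurisubharmonic function on it which is bounded from above is constant. All coverings of an Oka manifold are parabolic. We call a group \emph{linear} if it embeds in $GL_N(K)$ for some $N$ and some field $K$. Our main result is the following.

\begin{theorem}\label{intro}
Let $Y$ be a Stein manifold and let $\tY\to Y$ be a Galois covering with group $\Gamma$. Assume that $\tY$ is parabolic. Then $\Gamma$ has no non-abelian free subgroup, and every solvable or linear quotient of a finitely generated subgroup of $\Gamma$ is virtually nilpotent.
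\end{theorem}

It is in fact enough that $Y$ be Stein outside a proper analytic subset (see Theorem \ref{main}). We deduce a negative answer to L\'arusson's question, and to Gromov's question in the Stein category.

\begin{corollary}\label{oka}
\begin{itemize}
\item[(a)] No Stein Oka manifold is homotopy equivalent to a wedge of two circles.
\item[(b)] An open Riemann surface has an acyclic embedding into a Stein Oka manifold if and only if its fundamental group is abelian.
\item[(c)] A finitely generated group which is linear or solvable is the fundamental group of a Stein Oka manifold if and only if it is virtually nilpotent.
\end{itemize}
\end{corollary}

Let us review the earlier work. Ritter \cite{Rit13a} constructed acyclic embeddings into elliptic Stein surfaces for the open Riemann surfaces with abelian fundamental group. In \cite{Rit13b} he embedded every open Riemann surface acyclically into an elliptic manifold, using quotients of affine space by the free groups of Margulis. By Theorem \ref{intro} such quotients are never Stein. They also show that the Stein assumption cannot be dropped.

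Restrictions on the fundamental group were known in the presence of additional structure. Huckleberry and Oeljeklaus \cite{HO86} proved that a Stein homogeneous space of a solvable complex Lie group has virtually nilpotent fundamental group; see also \cite{Loe85,CL85}. Complex linear representations of the fundamental group have virtually abelian image for special compact K\"ahler manifolds \cite{Cam04}, and virtually nilpotent image for special quasi-projective manifolds \cite{CDY}. The last two results rest on Hodge theory, which is not available on a general Stein manifold. To our knowledge, no finitely presented group had been excluded for general Stein Oka manifolds.

The proof has three steps.
\begin{itemize}
\item We show that a Stein manifold is not parabolic if it carries a non-zero $(1,0)$-form $\eta$ with $\re(i\partial\bar\eta)\ge i\eta\wedge\bar\eta$ (Theorem \ref{liouville}). We combine a Hardy inequality of Donnelly--Fefferman type \cite{DF83} with a Monge--Amp\`ere equation. The way in which we use the equation, through a pointwise trace inequality, is borrowed from Chiose \cite{Chi16} and Popovici \cite{Pop16}.
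\item We apply this to a flat bundle of half-planes over $Y$ with real affine monodromy, which imitates the geometry of the Inoue surfaces \cite{Ino74}; compare the disc bundles of \cite{DO85}. This already excludes free subgroups (Corollary \ref{real}).
\item We let the half-plane bundle depend on a parameter in a compact space with an invariant measure (Section \ref{family}). This allows us to treat the affine group of any local field (Section \ref{local}). As in Delzant's work on K\"ahler groups \cite{Del10}, solvable groups are then handled by a theorem of Groves.
\end{itemize}

\section{Preliminaries}

Manifolds and coverings are connected. We write psh for plurisubharmonic. Our use of the word parabolic follows \cite{AS14}; no special exhaustion function is assumed to exist. We denote by $\HH$ the upper half-plane, with coordinate $z=x+iy$.

Connected complex Lie groups are Oka, and a manifold is Oka if and only if any one of its coverings is \cite[Chapter 5]{For17}. By interpolation, any two points of an Oka manifold lie on an entire curve. Since $\C$ is parabolic, all coverings of an Oka manifold are parabolic.

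Coverings of a Stein manifold are Stein \cite{Ste56}. So are its quotients by finite groups acting freely, and the total spaces of line bundles and principal $\C^*$-bundles over it. By \cite{DG60}, a locally Stein open subset of a Stein manifold is Stein, and a closed submanifold of $\C^N$ is a holomorphic retract of a neighborhood.

\smallskip

Let $\mm$ be a continuous non-negative $(n,n)$-form on an open subset of an $n$-dimensional complex manifold. A \emph{subsolution} for $\mm$ is a locally bounded psh function $w$ with $(\ddb w)^n\ge\mm$. We use the following facts.
\begin{itemize}
\item[(M1)] The regularized upper envelope of a non-empty family of non-positive subsolutions is a subsolution. The largest non-positive subsolution $v$ satisfies $(\ddb v)^n=\mm$, by the solution of the Dirichlet problem in balls \cite{BT76,BT82}.
\item[(M2)] If locally bounded psh functions $w_j$ decrease to a locally bounded function $w$, then $F(w_j)(\ddb w_j)^n\to F(w)(\ddb w)^n$ weakly for every $F\in C^\infty(\R)$ \cite{BT82}. (On a bounded interval, $F$ is a difference of convex increasing functions.)
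\item[(M3)] On an open subset of $\C^n$, let $\beta=\ddb|z|^2$ and $\mm=g\beta^n$. A locally bounded psh function $w$ is a subsolution if and only if $\sum H_{jk}w_{j\bar k}\ge n g^{1/n}$ in the sense of distributions for all constant positive hermitian matrices $H$ of determinant one \cite{GLZ19}. In particular, averages of uniformly bounded subsolutions are subsolutions.
\item[(M4)] Let $\Omega$ be a relatively compact domain with a smooth strictly psh defining function, and let $\mm$ be smooth and positive on $\overline\Omega$. Then there is a psh function $v\in C^\infty(\overline\Omega)$ with $(\ddb v)^n=\mm$ and $v|_{\partial\Omega}=0$ \cite[Theorem 1.1]{GL10}.
\end{itemize}

\smallskip

Let $K$ be a field and let $\alpha\in K^*$ be an element which is not a root of unity. We denote by $G_\alpha$ the subgroup of the affine group $\Aff(K)$ generated by $\xi\mapsto\alpha\xi$ and $\xi\mapsto\xi+1$. Thus
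\begin{equation}\label{Galpha}
G_\alpha=B\rtimes\langle\tau\rangle,\qquad \tau b\tau^{-1}=\alpha b\quad (b\in B),
\end{equation}
where $B$ is the additive group of the subring of $K$ generated by $\alpha^{\pm1}$, and $\tau$ has infinite order.

\begin{lemma}\label{groups}
Let $G$ be a finitely generated group which is solvable or linear, and not virtually nilpotent. Then a subgroup of $G$ maps onto some $G_\alpha$.
\end{lemma}

\begin{proof}
A free group of rank two maps onto every $G_\alpha$. By the Tits alternative \cite{Tit72}, a finitely generated linear group contains such a free group or is virtually solvable. We may therefore assume that $G$ is solvable. By a theorem of Groves \cite{Gro78}, in the form given in \cite{Bre07}, a subgroup of finite index of $G$ then has a homomorphism to $\Aff(K)$, for some field $K$, whose image is not virtually nilpotent. The linear parts of this image form an infinite finitely generated abelian group, so one of them, $\alpha$, is not a root of unity. The image is not abelian, so it contains a non-trivial translation. After an affine change of coordinate it contains $G_\alpha$.
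\end{proof}

\section{A Hardy inequality on Stein manifolds}

We consider smooth $(1,0)$-forms $\eta$ such that
\begin{equation}\label{H}
\re(i\partial\bar\eta)\ge i\eta\wedge\bar\eta .
\end{equation}
The basic example is $\eta=-\partial\log y$ on $\HH$, for which equality holds. This form has no zeros, and it is invariant under the group $\Aff^+(\R)$ of maps $z\mapsto az+c$ with $a>0$ and $c\in\R$.

For $\varepsilon>0$ we fix a smooth function $F_\varepsilon$ on $\R$ with
\[
F_\varepsilon=0\ \text{ on }[-\varepsilon,\infty),\qquad -1\le F_\varepsilon'\le0,\qquad F_\varepsilon(s)\ge -s-2\varepsilon .
\]
Then $0\le F_\varepsilon(s)\le -s$ for $s\le0$. If $\beta$ is a K\"ahler form we write $\Delta=\tr_\beta\ddb$.

\begin{lemma}\label{hardy}
Let $(\Omega,\beta)$ be a K\"ahler manifold of dimension $n$, and let $\eta$ satisfy \eqref{H}. Let $v$ be a smooth psh function such that $\chi=F_\varepsilon(v)$ has compact support, and set $T=\ddb v$. Let $g$ be a test function and let $g'$ be a continuous function with $0\le g'\le g$ and $T^n\ge g'\beta^n$. Then
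\begin{equation}\label{basic}
\Big(\int\chi\,|\eta|_\beta\, g'\beta^n\Big)^2\le 4n\int\chi\,T^n\cdot\int v\,\Delta g\,\beta^n .
\end{equation}
\end{lemma}

\begin{proof}
We have $F_\varepsilon'^2\le -F_\varepsilon'$. Stokes' formula for $i\chi\,\bar\partial v\wedge T^{n-1}$ therefore gives
\[
E:=\int i\partial\chi\wedge\bar\partial\chi\wedge T^{n-1}
\le-\int F_\varepsilon'(v)\,i\partial v\wedge\bar\partial v\wedge T^{n-1}=\int\chi\,T^n .
\]
By \eqref{H}, Stokes' formula for $i\chi^2\bar\eta\wedge T^{n-1}$ and the Cauchy--Schwarz inequality,
\[
I:=\int\chi^2\, i\eta\wedge\bar\eta\wedge T^{n-1}
\le-2\re\int\chi\, i\partial\chi\wedge\bar\eta\wedge T^{n-1}\le2\sqrt{EI}.
\]
Hence
\begin{equation}\label{hardy1}
\int\chi^2\, i\eta\wedge\bar\eta\wedge T^{n-1}\le4\int\chi\,T^n .
\end{equation}

At a given point, choose a $\beta$-orthonormal coframe in which $T$ is diagonal, with eigenvalues $\lambda_j\ge0$. Then
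\[
|\eta|_\beta^2\,\frac{T^n}{\beta^n}=\sum_j|\eta_j|^2\lambda_j\prod_{k\ne j}\lambda_k
\le \Delta v\,\sum_j|\eta_j|^2\prod_{k\ne j}\lambda_k
=\Delta v\cdot\frac{n\,i\eta\wedge\bar\eta\wedge T^{n-1}}{\beta^n}.
\]
Since $g'^2\le g\,T^n/\beta^n$, it follows that
\begin{equation}\label{pointwise}
\big(\chi\,|\eta|_\beta\,g'\big)^2\le g\,\Delta v\cdot\frac{n\,\chi^2\, i\eta\wedge\bar\eta\wedge T^{n-1}}{\beta^n}.
\end{equation}
We integrate the square root of \eqref{pointwise} and apply the Cauchy--Schwarz inequality. As $\int g\,\Delta v\,\beta^n=\int v\,\Delta g\,\beta^n$, the result follows from \eqref{hardy1}.
\end{proof}

\begin{theorem}\label{liouville}
On a parabolic Stein manifold $X$, every smooth $(1,0)$-form satisfying \eqref{H} vanishes identically.
\end{theorem}

\begin{proof}
Let $n=\dim X$, let $\psi$ be a smooth strictly psh exhaustion of $X$, and set $\beta=\ddb\psi$. Suppose that $|\eta|_\beta\ge c>0$ on some ball, and let $g\ge0$ be a non-zero test function supported in this ball. Choose large regular values $t_j\to\infty$ of $\psi$, and let $\Omega_j$ be the component of $\{\psi<t_j\}$ which contains $\supp g$. These domains exhaust $X$.

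For $0<\varepsilon_j<1$, (M4) gives a psh function $v_j\in C^\infty(\overline\Omega_j)$ with
\[
(\ddb v_j)^n=(g+\varepsilon_j)\beta^n,\qquad v_j|_{\partial\Omega_j}=0 .
\]
By the comparison principle $A_j(\psi-t_j)\le v_j\le0$, where $A_j$ does not depend on $\varepsilon_j$. We can thus choose $\varepsilon_j$ so small that $\varepsilon_j\int_{\Omega_j}(-v_j)\beta^n\le1$.

Set $m_j=\int(-v_j)g\beta^n$. These numbers are bounded from below by a positive constant. Indeed $\Delta v_j\ge ng^{1/n}$, so for a fixed non-zero test function $\xi\ge0$ supported in $\{g>0\}$ we have
\[
0<n\int\xi\,g^{1/n}\beta^n\le\int v_j\,\Delta\xi\,\beta^n\le C m_j .
\]
Therefore $\int(-v_j)(\ddb v_j)^n\le m_j+1\le C'm_j$. Lemma \ref{hardy}, with $g'=g$ and $\varepsilon\to0$, gives
\[
c^2m_j^2\le4nC'm_j\int v_j\,\Delta g\,\beta^n .
\]
The psh functions $u_j=v_j/m_j\le0$ thus satisfy
\[
\int u_j\,g\beta^n=-1,\qquad \int u_j\,\Delta g\,\beta^n\ge\frac{c^2}{4nC'} .
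\]
By the first relation, a subsequence converges in $L^1_{\rm loc}(X)$ to a psh function $u\le0$. By the second, $u$ is not constant. This is a contradiction.
\end{proof}

\begin{remark}
An Inoue surface is compact, hence parabolic, and the form $-\partial\log y$ descends to it from its universal covering $\HH\times\C$. So Theorem \ref{liouville} fails without the Stein assumption.
\end{remark}

\subsection{The real case}
Theorem \ref{liouville} is enough to treat the real affine group.

\begin{corollary}\label{real}
Let $Y$, $\tY$ and $\Gamma$ be as in Theorem \ref{intro}. Then every homomorphism from a subgroup of $\Gamma$ to $\Aff^+(\R)$ has abelian image. In particular, $\Gamma$ has no non-abelian free subgroup.
\end{corollary}

\begin{proof}
The quotient of $\tY$ by a subgroup of $\Gamma$ covers $Y$, so it is Stein. We may therefore assume that the homomorphism is defined on $\Gamma$. Suppose that its image $G$ is not abelian, and consider the quotients by the diagonal actions
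\[
X=(\tY\times\HH)/\Gamma\ \subset\ L=(\tY\times\C)/\Gamma .
\]
The affine line bundle $L\to Y$ has a holomorphic section by Cartan's Theorem B. It is thus a line bundle, and $L$ is Stein. The open subset $X$ is locally Stein in $L$, hence Stein. The form $-\partial\log y$ descends to $X$, so $X$ is not parabolic by Theorem \ref{liouville}.

On the other hand, let $u$ be a psh function on $X$ which is bounded from above. Its lift to $\tY\times\HH$ is constant (possibly $-\infty$) on each $\tY\times\{z\}$. So the lift is a $G$-invariant subharmonic function $h(z)$. The group $G$ contains a non-trivial translation and an element with linear part $a\ne1$, so its translations are dense in $\R$. Hence $h$ is a convex function of $y$ alone. It takes the same value at $y$ and at $ay$ for all $y>0$, so it is constant. Thus $X$ is parabolic, a contradiction.

The last assertion follows because a free group of rank two maps onto the group generated by $z\mapsto 2z$ and $z\mapsto z+1$.
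\end{proof}

\section{A Hardy inequality II: adding a compact parameter}\label{family}

In general, no subgroup of $G_\alpha$ has a non-abelian image in $\Aff^+(\R)$. We will see that $G_\alpha$ always acts in a suitable way on a compact family of half-planes.

An \emph{affine system} for a group $\Gamma$ is an action on $Z\times\HH$ of the form
\[
\gamma(\zeta,z)=\big(\gamma\zeta,\ a_\gamma z+c_\gamma(\zeta)\big).
\]
Here $Z$ is a compact metric space on which $\Gamma$ acts by homeomorphisms preserving a Borel probability measure $\nu$, the map $\gamma\mapsto a_\gamma>0$ is a homomorphism, and the functions $c_\gamma:Z\to\R$ are continuous. The purpose of this section is to prove the following.

\begin{theorem}\label{measure}
Let $Y$, $\tY$ and $\Gamma$ be as in Theorem \ref{intro}. For every affine system for $\Gamma$, there is a non-zero $\Gamma$-invariant positive Radon measure $\mu$ on $Z\times\HH$ such that
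\begin{equation}\label{blaschke}
\int_{Z\times\HH}\frac{y}{|z+i|^2}\,d\mu<\infty .
\end{equation}
\end{theorem}

Set $M=\tY\times\HH$ and $n=\dim M$. The group $\Gamma$ acts freely and properly on $Z\times M$ by
\[
\gamma(\zeta,p,z)=\big(\gamma\zeta,\ \gamma p,\ a_\gamma z+c_\gamma(\zeta)\big),
\]
and it maps the \emph{leaves} $\{\zeta\}\times M$ biholomorphically onto one another. Forms and differential operators are always taken along the leaves, and a subscript $\zeta$ denotes restriction to a leaf. A form is \emph{leafwise smooth} if it is smooth on each leaf and all its leafwise derivatives are Borel and locally bounded. The form $\eta=-\partial\log y$ is invariant and satisfies \eqref{H}.

By lifting a partition of unity from $Y$ we obtain a smooth function $\phi\ge0$ on $\tY$, whose support is proper over $Y$, such that $\sum_\gamma\phi\circ\gamma=1$. We also fix a coordinate ball $D\subset\tY$ whose translates are pairwise disjoint. Let $\Theta$ be an invariant, locally bounded Borel form of degree $2n$, whose support is compact modulo $\Gamma$. We set
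\[
\langle\Theta\rangle=\int_Z\int_M\phi\,\Theta_\zeta\,d\nu(\zeta).
\]

\begin{lemma}\label{stokes}
\begin{itemize}
\item[(i)] If $\Theta\ge0$, then $\int_Z\int_{D\times\HH}\Theta_\zeta\,d\nu\le\langle\Theta\rangle$. Equality holds if $\Theta$ vanishes outside the translates of $Z\times D\times\HH$.
\item[(ii)] If $R$ is an invariant leafwise smooth form of degree $2n-1$ whose support is compact modulo $\Gamma$, then $\langle dR\rangle=0$.
\end{itemize}
\end{lemma}

\begin{proof}
We insert $1=\sum_\gamma\phi\circ\gamma$ and change variables in each term, using the invariance of $\nu$. This gives
\[
\int_Z\int_M\mathbf 1_D\,\Theta\,d\nu=\int_Z\int_M\phi\,\Big(\sum_\gamma\mathbf 1_D\circ\gamma^{-1}\Big)\Theta\,d\nu ,
\]
which proves (i). In (ii), the form $\phi R$ has compact support on each leaf. By Stokes' formula and the same change of variables,
\[
\langle dR\rangle=-\int_Z\int_M d\phi\wedge R\,d\nu
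=-\int_Z\int_M\phi\; d\Big(\sum_\gamma\phi\circ\gamma^{-1}\Big)\wedge R\,d\nu=0 .
\]
Only finitely many terms of these sums contribute.
\end{proof}

In the next lemma we use that $Y$, and not only $\tY$, is Stein.

\begin{lemma}\label{exhaustion}
\begin{itemize}
\item[(i)] There is a holomorphic function $s$ on $\tY$, without zeros, such that $s\circ\gamma=a_\gamma s$ for all $\gamma\in\Gamma$.
\item[(ii)] There is an invariant function $\rho\ge0$ on $Z\times M$, continuous together with its leafwise derivatives and strictly psh on each leaf, such that the sets $\{\rho\le t\}$ are compact modulo $\Gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $\ell(p)=\sum_\gamma\phi(\gamma^{-1}p)\log a_\gamma$ satisfies $\ell\circ\gamma=\ell+\log a_\gamma$. So $\bar\partial\ell$ descends to $Y$, where it equals $\bar\partial\ell'$ for a smooth function $\ell'$. We take $s=e^{\ell-\ell'}$.

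Next, set $x_0(\zeta,p)=\sum_\gamma\phi(\gamma^{-1}p)\,c_\gamma(\gamma^{-1}\zeta)$. From $c_{\gamma\gamma'}(\zeta)=a_\gamma c_{\gamma'}(\zeta)+c_\gamma(\gamma'\zeta)$ we get $x_0(\gamma\zeta,\gamma p)=a_\gamma x_0(\zeta,p)+c_\gamma(\zeta)$. Hence the function
\[
\rho_0=\log\big(|s|^2+|z-x_0|^2\big)-\log y-\log|s|
\]
is invariant. It is positive, and for fixed $(\zeta,p)$ its sublevel sets are hyperbolic discs centered at $x_0+i|s|$, with radius depending only on the level.

The sum of the last two terms of $\rho_0$ is psh. The complex hessian of the first term extends smoothly to $\tY\times\mathbb P^1$, depends continuously on $\zeta$, and is positive along $\mathbb P^1$. Let $\psi$ be a smooth strictly psh exhaustion of $Y$. Since $Z\times\mathbb P^1$ is compact, over any compact subset of $Y$ this hessian becomes positive definite once we add a large multiple of $\ddb\psi$. So $\rho=\rho_0+\kappa(\psi)$ has the required properties if $\kappa\ge0$ is smooth, convex and increases fast enough.
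\end{proof}

Let $\beta$ be the euclidean K\"ahler form on $D\times\HH$. We fix an open set $W\Subset D\times\HH$, a non-zero test function $g\ge0$ on $W$, and a constant $c>0$ with $|\eta|_\beta\ge c$ on $W$. Let $\mm$ be the invariant form which equals $g\beta^n$ on $Z\times D\times\HH$ and vanishes outside the translates of this set. It is continuous. From now on $t$ is so large that $\Omega=\{\rho<t\}$ contains $Z\times\overline W$.

\begin{lemma}\label{solution}
There is a bounded invariant upper semicontinuous function $v\le0$ on $\Omega$, psh on each leaf, such that
\begin{equation}\label{estimate}
\int_Z\int v_\zeta\,\Delta g\,\beta^n\,d\nu\ \ge\ \frac{c^2}{4n}\int_Z\int(-v_\zeta)\,g\beta^n\,d\nu\ >\ 0 .
\end{equation}
\end{lemma}

\begin{proof}
\emph{The equation.} For $A$ large, $A(\rho-t)$ is a subsolution for $\mm_\zeta$ on every $\Omega_\zeta$. Let $v_\zeta$ be the largest non-positive subsolution on $\Omega_\zeta$. The resulting function $v$ is invariant, and by (M1)
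\[
A(\rho-t)\le v\le0,\qquad(\ddb v_\zeta)^n=\mm_\zeta .
\]
By the maximum principle $v<0$ on $Z\times\{g>0\}$.

Let us check that $v$ is upper semicontinuous. Fix $\zeta$. On a relatively compact open subset of $\Omega_\zeta$, and for $r$ small, let $w_r$ be the regularized upper envelope of the $v_{\zeta'}$ with $d(\zeta',\zeta)\le r$. By (M1) it is a subsolution for the minimum of the corresponding forms $\mm_{\zeta'}$. This minimum tends to $\mm_\zeta$ locally uniformly as $r\to0$. By (M2), the functions $w_r$ decrease to a non-positive subsolution for $\mm_\zeta$ on $\Omega_\zeta$. This limit is at most $v_\zeta$, which proves the claim. In particular $v$ is Borel, and
\[
m:=\int_Z\int(-v_\zeta)\,g\beta^n\,d\nu>0 .
\]

\emph{Regularization.} Fix $\varepsilon>0$. Choose $t'$ with $t-\varepsilon/A<t'<t$ such that $\Omega'=\{\rho<t'\}$ contains $Z\times\overline W$. Embed $Y$ in $\C^N$ as a closed submanifold, and let $P$ be a holomorphic retraction of a neighborhood onto $Y$. On a given relatively compact subset of $Y$, the map $q\mapsto P(q+h')$ is close to the identity for small $h'\in\C^N$. It thus lifts to a map $P_{h'}$ on the preimage in $\tY$, which is close to the identity and commutes with $\Gamma$. For $h=(h',h'')\in\C^N\times\C$ we set
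\[
\Phi_h(\zeta,p,z)=\big(\zeta,\ P_{h'}(p),\ z+h''s(p)\big).
\]
For small $h$, this map commutes with $\Gamma$, sends $\Omega'$ into $\Omega$, and is locally biholomorphic on each leaf. For a fixed point, $h\mapsto\Phi_h(\zeta,p,z)$ is a holomorphic submersion into the leaf.

Let $\theta\ge0$ be a radial test function of integral one on the unit ball of $\C^{N+1}$. For small $\delta>0$ define on $\Omega'$
\[
v^\delta=\int v\circ\Phi_{\delta h}\ \theta(h)\,dh,\qquad T_\delta=\ddb v^\delta .
\]
The function $v^\delta$ is invariant and psh on each leaf. It is leafwise smooth, because it is obtained from $v_\zeta$ by a smooth kernel independent of $\zeta$. Since $v\circ\Phi_h$ is psh in $h$, the functions $v^\delta$ decrease to $v$ as $\delta\to0$. Finally, for $|h|\le\delta$ we have on $W$
\[
\big(\ddb(v_\zeta\circ\Phi_h)\big)^n=\Phi_h^*(g\beta^n)\ge g_\delta\beta^n,\qquad g_\delta:=\max(g-C\delta,0).
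\]
By (M3), $T_\delta^n\ge g_\delta\beta^n$ on $Z\times W$.

\emph{The estimate.} Set $\chi_\delta=F_\varepsilon(v^\delta)$. As $v^\delta\ge A(\rho-t)$, this function is supported in $\{\rho\le t-\varepsilon/A\}$, which is contained in $\Omega'$ and is compact modulo $\Gamma$. The proof of \eqref{hardy1} uses only the Cauchy--Schwarz inequality and Stokes' formula for the forms
\[
i\chi_\delta\,\bar\partial v^\delta\wedge T_\delta^{n-1},\qquad i\chi_\delta^2\,\bar\eta\wedge T_\delta^{n-1}.
\]
These forms are invariant, so Lemma \ref{stokes}(ii) applies to them, and we obtain
\[
\big\langle\chi_\delta^2\,i\eta\wedge\bar\eta\wedge T_\delta^{n-1}\big\rangle\le4\,\langle\chi_\delta\,T_\delta^n\rangle .
\]
Now we integrate the square root of \eqref{pointwise}, with $g'=g_\delta$, over $Z\times W$. The Cauchy--Schwarz inequality and Lemma \ref{stokes}(i) give
\begin{equation}\label{delta}
\Big(c\int_Z\int\chi_\delta\,g_\delta\beta^n\,d\nu\Big)^2\le4n\,\langle\chi_\delta\,T_\delta^n\rangle\int_Z\int v^\delta\,\Delta g\,\beta^n\,d\nu .
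\end{equation}

Let $\delta\to0$. On each leaf, the measures $\phi\chi_\delta T_\delta^n$ are supported in a fixed compact subset of $\Omega'_\zeta$. By (M2) their masses tend to $\int\phi\,F_\varepsilon(v_\zeta)\,\mm_\zeta$. These masses are bounded uniformly in $\zeta$ and $\delta$, by the Chern--Levine--Nirenberg inequality and the compactness of $Z$. By dominated convergence and Lemma \ref{stokes}(i),
\[
\langle\chi_\delta\,T_\delta^n\rangle\to\langle F_\varepsilon(v)\,\mm\rangle\le m .
\]
Dominated convergence also applies to the other two integrals in \eqref{delta}. Letting then $\varepsilon\to0$, we find $c^2m^2\le4nm\int_Z\int v_\zeta\,\Delta g\,\beta^n\,d\nu$. This is \eqref{estimate}.
\end{proof}

As $t\to\infty$ there is no compactness in the variable $\zeta$. However, \eqref{estimate} is linear in $v$, so it survives in a weak limit of measures.

\begin{proof}[Proof of Theorem \ref{measure}]
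Let $u_t$ be the function of Lemma \ref{solution} on $\{\rho<t\}$, multiplied by a positive constant so that $\int_Z\int u_t\,g\beta^n\,d\nu=-1$. We extend it by zero to $Z\times M$. For a continuous function $f\ge0$ on $Z$, set
\[
u_t^f=\int_Z f(\zeta)\,u_t(\zeta,\cdot)\,d\nu(\zeta).
\]
On any relatively compact open subset of $M$, this function is psh and non-positive for $t$ large. Since $\int u_t^1\,g\beta^n=-1$, the functions $u_t^1$ remain bounded in $L^1_{\rm loc}(M)$ as $t\to\infty$.

Let $dV$ be a $\Gamma$-invariant smooth volume form on $\tY$, and let $dA=y^{-2}dx\,dy$. The positive measures $(-u_t)\,\nu\otimes dV\otimes dA$ on $Z\times M$ are invariant and have locally bounded mass. Along a sequence $t\to\infty$ they converge weakly to an invariant Radon measure $U$. Then $u_t^f$ converges in the sense of distributions to a psh function $u^f\le0$ on $M$, and the image of $fU$ on $M$ is $(-u^f)\,dV\otimes dA$.

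Since $\tY$ is parabolic, $u^f(p,z)=h^f(z)$ for a subharmonic function $h^f\le0$ on $\HH$. As this holds for every $f$, the measure $U$ is the product of $dV$ and a Radon measure $U_0$ on $Z\times\HH$. The measure $U_0$ is invariant, because $U$ and $dV$ are.

Let $\mathcal D$ be the space of compactly supported functions on $Z\times\HH$ which are continuous together with all their derivatives in $x,y$. It is stable under $\Gamma$, and the operator $\Delta_\HH=y^2(\partial_x^2+\partial_y^2)$ commutes with $\Gamma$. So
\[
\mu(\Xi)=-\int\Delta_\HH\Xi\ dU_0,\qquad\Xi\in\mathcal D,
\]
is an invariant linear form. If $\Xi=f(\zeta)\xi(z)$ with $f,\xi\ge0$, then $\mu(\Xi)=\int h^f\Delta_\HH\xi\,dA\ge0$. Any $\Xi\ge0$ in $\mathcal D$ is a limit, uniformly with two derivatives in $x,y$, of sums $\sum_k f_k(\zeta)\,\Xi(\zeta_k,z)$, where $(f_k)$ is a partition of unity on $Z$. Hence $\mu$ is a positive Radon measure.

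The image of $\mu$ on $\HH$ is a positive multiple of the Riesz measure of $h^1$. The Riesz measure of a non-positive subharmonic function satisfies the Blaschke condition, which gives \eqref{blaschke}. Finally, \eqref{estimate} gives $\int u^1\Delta g\,\beta^n\ge c^2/4n$. So $h^1$ is not harmonic, and $\mu\ne0$.
\end{proof}

\section{Affine groups over local fields}\label{local}

We now construct affine systems for which the conclusion of Theorem \ref{measure} fails.

\begin{proposition}\label{system}
Every group $G_\alpha$ has an affine system with no non-zero invariant positive Radon measure satisfying \eqref{blaschke}.
\end{proposition}

\begin{proof}
The field generated by $\alpha$ embeds in a local field $k$ in which $|\alpha|\ne1$. If $\alpha$ is transcendental over the prime field, one can take $k=\R$ or $k=\mathbb F_p((\alpha))$. Otherwise $\alpha$ is an algebraic number which is not a root of unity, and Kronecker's theorem gives a suitable completion. As $G_\alpha=G_{\alpha^{-1}}$, we may assume $|\alpha|<1$.

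We use the notation of \eqref{Galpha}. For $R>1$ set $\Pi_R=\{|x|\le R,\ R^{-1}\le y\le R\}\subset\HH$. In each of the two cases below we define an affine system and a number $0<r<1$ with the following property: for every non-zero invariant positive Radon measure $\mu$ there is $C>0$ such that
\begin{equation}\label{count}
\mu\big(Z\times\{|x|\le C,\ C^{-1}r^m\le y\le Cr^m\}\big)\ge C^{-1}r^{-m}\qquad\text{for all }m\ge1 .
\end{equation}
The integral of $y$ over the set in \eqref{count} is then at least $C^{-2}$. If \eqref{blaschke} held, this integral would tend to zero as $m\to\infty$. So \eqref{count} proves the proposition.

\smallskip
\emph{The archimedean case.} Here $B\subset\C$. Write $\alpha=re$ with $r=|\alpha|$. Let $Z$ be the closure of $\{e^j:j\in\Z\}$ in the unit circle, with its Haar measure. We set
\[
b(\zeta,z)=\big(\zeta,\ z+\re(b\bar\zeta)\big),\qquad\tau(\zeta,z)=(e\zeta,\ rz).
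\]
These maps satisfy $\tau b\tau^{-1}=\alpha b$, so they define an affine system.

The open sets $Z_j=\{\re(e^j\bar\zeta)>1/2\}$ cover $Z$. Hence $Q=Z_j\times\Pi_R$ has positive measure for some $j$ and $R$. With $b=\alpha^j$ we have $|b|/2<\re(b\bar\zeta)\le|b|$ on $Z_j$. Consider the sets $\tau^m\big((lb)Q\big)$, where $l$ is an integer with $0\le l<r^{-m}$. Each of them has measure $\mu(Q)$, and no point belongs to more than $4R/|b|+1$ of them. They all lie in
\[
Z\times\{|x|\le R+|b|,\ R^{-1}r^m\le y\le Rr^m\}.
\]
This gives \eqref{count}.

\smallskip
\emph{The non-archimedean case.} Let $N$ be the closure of $B$ in $k$, and let $N_0=\{\xi\in N:|\xi|\le1\}$. Then $\alpha N_0$ is an open subgroup of the compact group $N_0$, and it does not contain $1$. Let $q\ge2$ be its index, and let $d_0,\dots,d_{q-1}$ represent its cosets. For each $J\in\Z$, the map
\[
(\zeta_j)_{j\ge J}\longmapsto\sum_{j\ge J}d_{\zeta_j}\alpha^j,\qquad \zeta_j\in\{0,\dots,q-1\},
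\]
is a homeomorphism onto $\alpha^JN_0$, and it carries the uniform product measure to the Haar measure.

Let $Z=\{0,\dots,q-1\}^{\Z}$, with the uniform product measure $\nu$. The group $B$ acts on $Z$ by addition with carries: if $b\in B\cap\alpha^JN_0$, we define $b\zeta$ by
\[
(b\zeta)_j=\zeta_j\quad\text{for }j<J,\qquad
\sum_{j\ge J}d_{(b\zeta)_j}\alpha^j=b+\sum_{j\ge J}d_{\zeta_j}\alpha^j .
\]
By uniqueness of expansions, this does not depend on $J$. It is an action by homeomorphisms preserving $\nu$. Let $\tau$ act by the shift $(\tau\zeta)_j=\zeta_{j-1}$, and put $r=1/q$. We set
\[
c_b(\zeta)=\sum_{j\in\Z}q^{-j}\big((b\zeta)_j-\zeta_j\big),\qquad
b(\zeta,z)=\big(b\zeta,\ z+c_b(\zeta)\big),\qquad\tau(\zeta,z)=(\tau\zeta,\ rz).
\]
The series converges uniformly, since its terms vanish for $j<J$. From the definitions,
\[
c_{b+b'}(\zeta)=c_b(b'\zeta)+c_{b'}(\zeta),\qquad \tau(b\zeta)=(\alpha b)(\tau\zeta),\qquad c_{\alpha b}(\tau\zeta)=r\,c_b(\zeta).
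\]
So we have an affine system.

Choose $R$ such that $Q=Z\times\Pi_R$ has positive measure. Since $B$ is dense in $N$, there is a set $S_m\subset B\cap N_0$ of representatives of the $q^m$ cosets of $\alpha^mN_0$ in $N_0$. For $b\in S_m$ we have $|c_b|\le q$. So the sets $b(\tau^mQ)$, each of measure $\mu(Q)$, lie in
\[
Z\times\{|x|\le R+q,\ R^{-1}r^m\le y\le Rr^m\}.
\]
It remains to bound their overlap. Fix $(\zeta,z)$, suppose that it belongs to $b(\tau^mQ)$, and set $\zeta'=(-b)\zeta$. Then $|x+c_{-b}(\zeta)|\le Rq^{-m}$. Since $0\le\sum_{j\ge m}q^{-j}\zeta'_j\le q^{1-m}$, the number
\[
\sigma(b)=\sum_{j=0}^{m-1}q^{-j}\zeta'_j
\]
lies in an interval of length $(2R+q)q^{-m}$ which does not depend on $b$. Distinct elements of $S_m$ give distinct words $(\zeta'_0,\dots,\zeta'_{m-1})$, so the numbers $\sigma(b)$ are distinct integer multiples of $q^{1-m}$. Hence $(\zeta,z)$ belongs to at most $R+2$ of our sets. This gives \eqref{count}.
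\end{proof}

We can now prove the main theorem, in a form which also covers smooth algebraic varieties.

\begin{theorem}\label{main}
Let $Y$ be a complex manifold which is Stein outside a proper closed analytic subset. Let $\tY\to Y$ be a Galois covering with group $\Gamma$, and assume that $\tY$ is parabolic. Then no subgroup of $\Gamma$ maps onto a group $G_\alpha$. In particular $\Gamma$ has no non-abelian free subgroup, and every solvable or linear quotient of a finitely generated subgroup of $\Gamma$ is virtually nilpotent.
\end{theorem}

\begin{proof}
The complement of a proper analytic subset of $\tY$ is connected. It is also parabolic, because psh functions which are bounded from above extend across analytic sets. So we may assume that $Y$ is Stein.

Suppose that $\Gamma'\subset\Gamma$ maps onto $G_\alpha$. Then the system of Proposition \ref{system} is an affine system for $\Gamma'$, with the same invariant measures. The manifold $\tY/\Gamma'$ covers $Y$, so it is Stein. Theorem \ref{measure}, applied to $\tY\to\tY/\Gamma'$, contradicts Proposition \ref{system}. The remaining assertions follow from Lemma \ref{groups} and the fact that $G_\alpha$ has two generators.
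\end{proof}

\begin{proof}[Proof of Corollary \ref{oka}]
The universal covering of an Oka manifold is parabolic, so Theorem \ref{main} applies to the fundamental group of a Stein Oka manifold. This proves (a) and the necessity in (c). It also proves the necessity in (b), since the fundamental group of an open Riemann surface is free.

Let $S$ be an open Riemann surface with abelian fundamental group, and let $\iota:S\to\C^3$ be a proper holomorphic embedding. If $S$ is simply connected, then $\iota$ is acyclic. Otherwise $S=\{r_1<|z|<r_2\}$ with $0\le r_1<r_2\le\infty$, and $z\mapsto(z,\iota(z))$ is an acyclic embedding into $\C^*\times\C^3$.

Finally, let $\Gamma$ be finitely generated and virtually nilpotent. It has a torsion-free nilpotent normal subgroup $\Gamma_0$ of some finite index $d$. Let $G$ be the complex Malcev completion of $\Gamma_0$, a simply connected nilpotent complex Lie group. The quotient $\Gamma_0\backslash G$ is an iterated principal $\C^*$-bundle, so it is Stein. The group $\Gamma$ acts holomorphically, by right translation of the argument, on
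\[
\widehat G=\{F:\Gamma\to G\ :\ F(\gamma_0\gamma)=\gamma_0F(\gamma)\text{ for }\gamma_0\in\Gamma_0\}\cong G^d,
\]
and $\Gamma_0$ acts on it as a subgroup of $\Gamma_0^d$. Embed the finite group $\Gamma/\Gamma_0$ in some $SL_N(\C)$, on which it acts by left translation. Then $\Gamma$ acts freely and properly on the simply connected Oka manifold $\widehat G\times SL_N(\C)$. The quotient by $\Gamma_0$ covers $(\Gamma_0\backslash G)^d\times SL_N(\C)$, so it is Stein. Hence the quotient by $\Gamma$ is a Stein Oka manifold, and its fundamental group is $\Gamma$.
\end{proof}

\begin{remark}
Theorem \ref{main} shows that no free and properly discontinuous holomorphic action of a non-abelian free group on $\C^n$ has a Stein quotient. It also shows that the complement of a closed hypersurface in $\C^n$, algebraic or not, is not Oka when its fundamental group contains such a free group.
\end{remark}

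\begin{remark}
We do not know whether every finitely generated subgroup of $\Gamma$ in Theorem \ref{main} is virtually nilpotent. Our argument says nothing about Gromov's question for elliptic manifolds which have no Stein Zariski open subset.
\end{remark}

\end{document}
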